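\documentclass[12pt]{amsart}
\usepackage{a4wide,enumerate,amssymb}
\allowdisplaybreaks

\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\newcommand{\R}{{\mathbb R}}
\renewcommand{\S}{{\mathbb S}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\Ma}{{\mathrm{Ma}}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Evaporation and condensation layers]{Large-amplitude evaporation and condensation layers for a multi-species Boltzmann system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Evaporation and condensation layers are constructed for the nonlinear hard-sphere Boltzmann equation in a half-space, without smallness assumptions and without truncating the collision operator. The gas consists of one or several species with arbitrary masses. It is proved that the Riemann problem for the compressible Euler equations, with the boundary condition defined by these layers, is solvable for every wall state and every outer state. Furthermore, the three families of layers found numerically by Sone, Aoki, and their coworkers are shown to exist in explicit ranges. For equal masses, these include condensation at every temperature for Mach numbers up to $0.8$ and from $1.29$ on, and evaporation for all Mach numbers up to $0.52$. Existence for the remaining Mach numbers is reduced to two nonexistence statements. The proofs combine estimates that are uniform in the length of a slab with a degree argument based on the entropy flux.
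\end{abstract}

\maketitle

\section{Introduction}\label{sec.intro}

We study the steady evaporation and condensation of a gas, or of a gas mixture, at a plane wall. The flow is described by a solution to the Boltzmann equation in a half-space, called a Knudsen layer, which joins the Maxwellian emitted by the wall to another Maxwellian at infinity. The set of states that can be reached at infinity is the boundary condition for the compressible Euler equations at a phase interface. We start by recalling what is known about this set.

Its shape was determined by Sone, Aoki, and their coworkers through asymptotic analysis and numerical computations, mostly for a relaxation model; see \cite{ASY90,Son07} and the survey \cite{BGS06}. For a single species flowing normally to the wall, they found three families. Evaporation takes place on a {\em curve}, parametrized by Mach numbers up to one. Subsonic condensation takes place on a {\em surface}: the Mach number and the temperature can be prescribed, and they determine the pressure. Supersonic condensation fills a {\em three-dimensional region}, whose boundary is the image of that surface under the Rankine--Hugoniot relations.

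The linearized half-space problem was solved by Bardos, Caflisch, and Nicolaenko \cite{BCN86} and by Coron, Golse, and Sulem \cite{CGS88}, and for binary mixtures by Aoki, Bardos, and Takata \cite{ABT03}. The absence of supersonic evaporation in a linearized model goes back to \cite{ArCe80}. Ukai, Yang, and Yu \cite{UYY03} constructed nonlinear layers for data close to the Maxwellian at infinity. Liu and Yu \cite{LiYu13} and Bernhoff and Golse \cite{BeGo21} analyzed transitions between the regimes, again for small amplitudes. For large amplitudes, necessary conditions were derived from the conservation laws and the $H$-theorem in \cite{BGH01,STG01}. Arkeryd and Nouri obtained large $L^1$ solutions in a bounded slab \cite{ArNo98,ArNo00a} and, for a collision operator truncated at large and at grazing velocities, in a half-space \cite{ArNo00b}.

For mixtures, the theory near equilibrium rests on the spectral gap of the linearized operator. It was estimated explicitly by Daus, J\"ungel, Mouhot, and Zamponi \cite{DJMZ16} for equal masses and by Briant and Daus \cite{BrDa16} for different masses; see \cite{DLZ26} for a recent application to steady flows of small amplitude.

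Perturbative methods do not reach the main part of the picture described above, since the wall is at rest while the gas at infinity has a Mach number of order one. To our knowledge, the existence of such layers has been open for the Boltzmann equation, even for one species. Our goal is to construct them. In place of the spectral gap, we use the nonlinear form of the structure that underlies \cite{DJMZ16}: collisions between different species leave only a common velocity and a common temperature, so that at most two equilibria carry a given set of fluxes with nonzero flow.

\subsection{The half-space problem}

We consider $n\ge1$ species with masses $m_i>0$. The distribution function $F=(F_1,\ldots,F_n)$ depends on $x\ge0$ and $v=(v_1,v_\perp)\in\R^3$ and solves
\begin{equation}\label{BE}
  v_1\pa_xF_i=Q_i(F):=Q_i^+(F)-\nu_i(F)F_i,\quad 1\le i\le n,
\end{equation}
where $Q_i^+(F)=\sum_jQ_{ij}^+(F_i,F_j)$ and
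$$
  Q_{ij}^+(f,g)=b_{ij}\int_{\R^3\times\S^2}|v-v^*|f(v')g(v'^*)dv^*d\sigma,\quad
  \nu_i(F)=\sum_{j=1}^nb_{ij}\int_{\R^3}|v-v^*|F_j(v^*)dv^*.
$$
Here, $d\sigma$ is the uniform {\em probability} measure on $\S^2$, and
$$
  v'=\frac{m_iv+m_jv^*+m_j|v-v^*|\sigma}{m_i+m_j},\quad
  v'^*=\frac{m_iv+m_jv^*-m_i|v-v^*|\sigma}{m_i+m_j}.
$$

A {\em state} is a vector $U=(\rho_1,\ldots,\rho_n,u,\theta)$ with $\rho_i\ge0$, $\rho:=\sum_i\rho_i>0$, $u\in\R$, and $\theta>0$. Its Maxwellian, pressure, sound speed, and Mach number are
$$
  M_{U,i}=\rho_i\Big(\frac{m_i}{2\pi\theta}\Big)^{3/2}e^{-m_i|v-ue_1|^2/(2\theta)},\quad
  p=\rho\theta,\quad c_s^2=\frac{5p}{3\sum_im_i\rho_i},\quad \Ma=\frac{|u|}{c_s}.
$$
For $t>0$, we write $tU$ for the state with Maxwellian $tM_U$. Given the state $W$ of the wall, the boundary conditions read as
\begin{equation}\label{BC}
  F(0,v)=M_W(v)\quad\mbox{for }v_1>0,\qquad F(x,\cdot)\to M_U\quad\mbox{in }L^1(\R^3)\mbox{ as }x\to\infty.
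\end{equation}
We call $U$ the {\em far field}. The gas evaporates if $u>0$ and condenses if $u<0$.

\subsection{Fluxes and conjugate states}\label{sec.flux}

The flux of $f=(f_i(v))$ is $J(f)=(\Gamma_1,\ldots,\Gamma_n,P,E)$, where
$$
  \Gamma_i=\int v_1f_idv,\quad P=\sum_im_i\int v_1^2f_idv,\quad E=\sum_im_i\int v_1|v|^2f_idv.
$$
We set $\Gamma=\sum_i\Gamma_i$ and $q=\sum_im_i\Gamma_i$. The flux $J(U):=J(M_U)$ of a state is given by $\Gamma_i=\rho_iu$, $P=qu+p$, and $E=qu^2+5\Gamma\theta$. Since $\Ma^2=3qu/(5p)$, this gives
\begin{equation}\label{RH}
  4qu^2-5Pu+E=0,\qquad \frac{qE}{P^2}=\kappa(\Ma),\quad\mbox{where }\kappa(s)=\frac{25s^2(s^2+3)}{(5s^2+3)^2}.
\end{equation}
The function $\kappa$ increases on $[0,1]$ from $0$ to $25/16$, decreases on $[1,\infty)$ to the limit $1$, and satisfies $\kappa(1/\sqrt5)=1$.

A state with $u\ne0$ is determined by its flux and its velocity, and it is subsonic if and only if $qu<5P/8$. If $0<\Ma\le1/\sqrt5$ or $\Ma=1$, no other state has the same flux. For all other $\Ma>0$, there is exactly one such state, the {\em conjugate} state $\widehat U$, and
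\begin{equation}\label{conj}
  \Ma(\widehat U)^2=\frac{\Ma(U)^2+3}{5\Ma(U)^2-1}.
\end{equation}
Conjugate states are the two sides of a standing shock of the Euler equations.

\subsection{Assumptions}

The following hypotheses are used throughout.
\begin{enumerate}
\item[(A1)] The constants $b_{ij}$ satisfy $b_{ij}=b_{ji}>0$.
\item[(A2)] The wall state $W$ has zero velocity and positive densities $\rho_{W,i}$.
\item[(A3)] All distribution functions are axisymmetric, i.e., they depend on $v$ only through $v_1$ and $|v_\perp|$.
\end{enumerate}
Assumption (A1) covers hard spheres with arbitrary diameters, and (A3) means that the flow is normal to the wall. Equation \eqref{BE} is invariant under the scalings
\begin{equation}\label{scal}
  F\mapsto tF(tx,v),\qquad F\mapsto t^3F(x,tv),\qquad t>0.
\end{equation}
We may therefore suppose that $\rho_W=\theta_W=p_W=1$.

\subsection{Notation and definitions}

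Let $0<L\le\infty$ and $I=[0,L]\cap\R$. A {\em solution of length $L$} is a nonnegative continuous function $F$ on $I\times\{v_1\ne0\}$ which is bounded by some Gaussian $Ce^{-c|v|^2}$ and solves \eqref{BE} classically for every $v$ with $v_1\ne0$. By dominated convergence, $F\in C(I;L^1)$, and $\nu_i(F)$, $Q_i^+(F)$ are continuous on $I\times\R^3$. The {\em inflow} of $F$ is the function $\varphi$ equal to $F(0,v)$ for $v_1>0$ and to $F(L,v)$ for $v_1<0$; the second part is absent if $L=\infty$. A solution of length zero is, by convention, the function $\varphi$ itself.

A {\em layer} is a solution of infinite length that has a far field. We denote by $\B$ the set of far fields of layers with inflow $M_W$. The entropy flux is
$$
  \Phi(f)=\sum_i\int v_1(f_i\log f_i-f_i)dv,\qquad \Phi(U):=\Phi(M_U).
$$

\subsection{Main results}

The first theorem states that $\B$ is rich enough to serve as a boundary condition for the Euler equations of the mixture,
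\begin{equation}\label{Euler}
\begin{gathered}
  \pa_t\rho_i+\pa_x(\rho_iu)=0,\qquad \pa_t(\varrho u)+\pa_x(\varrho u^2+p)=0,\\
  \pa_t(\varrho u^2+3p)+\pa_x(\varrho u^3+5pu)=0,\qquad\varrho=\textstyle\sum_im_i\rho_i.
\end{gathered}
\end{equation}
We use the formulation of the boundary Riemann problem due to Dubois and LeFloch \cite{DuLe88}. There is no restriction on the data.

\begin{theorem}[Boundary Riemann problem]\label{thm.riem}
For every state $U_\infty$, there exists a solution to \eqref{BE}--\eqref{BC}, with some far field $U$, such that the entropy solution to the Riemann problem for \eqref{Euler} with left state $U$ and right state $U_\infty$ contains no wave of negative speed.
\end{theorem}

Thus, any wall is connected to any outer gas by a Knudsen layer followed by Euler waves in the region $x\ge0$.

Next, we prescribe the far field. A subsonic state with $u<0$ is called {\em absorbed} if it is the far field of a layer with zero inflow. Let $\Ma_c$ be the infimum of the Mach numbers of absorbed states, and $\Ma_c=1$ if there are none. For a state $U$, let
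$$
  S(U)=\{t>0:tU\in\B\}.
$$
This set describes the admissible pressures for given velocity, temperature, and composition.

\begin{theorem}[Condensation]\label{thm.cond}
It holds $\Ma_c>1/\sqrt5$, and $\Ma_c>4/5$ if $m_1=\cdots=m_n$. Let $U$ be any state with $u<0$.
\begin{enumerate}[\rm (i)]
\item If $\Ma(U)<\Ma_c$, then $S(U)$ is nonempty and compact.
\item If $\Ma(U)>1$ and $\Ma(\widehat U)<\Ma_c$, then $S(U)$ contains every $t>\max S(\widehat U)$.
\end{enumerate}
\end{theorem}

\begin{remark}\rm
For one species, and for the equal-mass mixtures of \cite{DJMZ16} with hard-sphere kernels, (i) applies whenever $\Ma\le0.8$ and (ii) whenever $\Ma\ge\sqrt{91/55}=1.286\ldots$ The threshold in (ii) is the Rankine--Hugoniot image of the subsonic family, as in the computations. The far field may have $\rho_i=0$ for some $i$. Then $\Gamma_i=0$, so this species is diffusely reflected by the wall. Hence, the theorem includes condensation through a noncondensable gas.
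\qed
\end{remark}

\begin{theorem}[Evaporation]\label{thm.evap}
Every $U\in\B$ with $u>0$ satisfies $\Ma(U)<3$. For every $s\in(0,1]$, there exists $U\in\B$ with $u>0$ such that either $\Ma(U)=s$, or $U$ is supersonic and $\Ma(\widehat U)\le s$. In particular:
\begin{enumerate}[\rm (i)]
\item every Mach number in $(0,\sqrt{3/11}]$ is attained by an evaporation layer;
\item there is an evaporation layer with $1\le\Ma<3$;
\item if there is no supersonic evaporation layer, every Mach number in $(0,1]$ is attained.
\end{enumerate}
\end{theorem}

The layers are obtained as limits of solutions in slabs $[0,L]$. The argument has three steps.

{\em Step 1: Estimates independent of $L$.} We show that bounds on $J$ and $\Phi$, with $\Gamma$, $P$, and $E$ bounded away from zero, imply a Gaussian upper bound for $F$ and a lower bound for $\nu_i$ (Proposition \ref{prop.apr}). Three degeneracies have to be excluded. Fast particles moving parallel to the wall are controlled by a Povzner inequality with an additional weight on grazing velocities. Cold dense regions produce too much entropy, and cold beams carry too much entropy flux.

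{\em Step 2: Choice of the artificial boundary condition.} At $x=L$, we inject a Maxwellian whose densities and temperature are unknowns, determined by constraints on $J(F)$. The constraints are chosen in such a way that the $H$-theorem bounds these unknowns and, in the limit, distinguishes a state from its conjugate.

{\em Step 3: Continuation.} The degree of the constrained problem is computed for $L=0$, where the problem is finite-dimensional. We then follow a continuum of solutions until it meets the desired far field or wave curve.

Let us state what remains open. The computations suggest that $\Ma_c=1$ and that supersonic evaporation is impossible. We do not prove these two statements. By Theorems \ref{thm.cond} and \ref{thm.evap}, they would give evaporation for all $\Ma\le1$ and condensation for all $\Ma\neq1$. Theorem \ref{thm.riem} does not depend on them. We also do not address uniqueness, tangential flow, the time-dependent hydrodynamic limit, or the strict positivity of each $\rho_i$ in the far field of an evaporating mixture.

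Section \ref{sec.prop} collects properties of the collision operator and the entropy flux. The uniform estimates are derived in section \ref{sec.apr}, and the continuation principle in section \ref{sec.cont}. Theorems \ref{thm.cond}, \ref{thm.evap}, and \ref{thm.riem} are proved in sections \ref{sec.cond}, \ref{sec.evap}, and \ref{sec.riem}, respectively.

\section{Properties of the kinetic model}\label{sec.prop}

\subsection{The collision operator}

For a collision between the species $i$ and $j$, we write $r=|v-v^*|$ and $\E=m_i|v|^2+m_j|v^*|^2$, and we define $\tau\in[0,1]$ by
$$
  m_i|v'|^2=\tau\E,\qquad m_j|v'^*|^2=(1-\tau)\E.
$$
The exchange of pre- and post-collisional variables preserves $r\,dvdv^*d\sigma$. In particular,
\begin{equation}\label{weak}
  \int Q_{ij}^+(f,g)\chi dv=b_{ij}\int rf(v)g(v^*)\chi(v')dvdv^*d\sigma.
\end{equation}

\begin{lemma}[Angular averages]\label{lem.ang}
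For $v\ne v^*$, $t>0$, and $k\ge0$,
\begin{gather}
  \sigma\{|v_1'|\le t\}\le Ct/r,\qquad \sigma\{\min(\tau,1-\tau)\le t\}\le Ct,\label{ang1}\\
  \int\big(\tau^k+(1-\tau)^k\big)d\sigma\le\frac{C}{k+1},\qquad
  r\int\frac{\tau^k\,d\sigma}{|v_1'|^{1/4}|v'|^{3/4}}\le\frac{C}{(k+1)^{1/6}},\label{ang2}
\end{gather}
where $C$ depends only on the masses.
\end{lemma}

\begin{proof}
The velocity $v'$ is uniformly distributed on a sphere with radius comparable to $r$, and an affine function of $\sigma$ is uniformly distributed on an interval. This gives the first bound, as well as $\sigma\{|v'|\le t\}\le Ct^2/r^2$.

The function $\tau$ is affine in $\sigma$. Splitting $\E$ into the center-of-mass and the relative energy, we see that the mean of $\tau$ is a convex combination of $m_i/(m_i+m_j)$ and $m_j/(m_i+m_j)$. Let $\mu$ be the smaller of these numbers. If the range of $\tau$ comes within $\mu/2$ of $0$ or $1$, its length is at least $\mu$. This proves the second bound, and the third one follows by integration. The last one is H\"older's inequality, since
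$$
  \big\||v_1'|^{-1/4}\big\|_{L^3(d\sigma)}\le Cr^{-1/4},\quad
  \big\||v'|^{-3/4}\big\|_{L^2(d\sigma)}\le Cr^{-3/4},\quad
  \|\tau^k\|_{L^6(d\sigma)}\le C(k+1)^{-1/6}. \qedhere
$$
\end{proof}

The next lemma is a version of the regularizing property of the gain term \cite{Car57,Lio94}. Its proof uses a maximal estimate for the Radon transform of the type studied in \cite{ObSt82}. We set $[f]=\|f\|_{L^1}^{2/3}\|f\|_{L^\infty}^{1/3}$.

\begin{lemma}[Gain term]\label{lem.gain}
Let $a>0$ and $|f|,|g|\le C_0e^{-a|v|^2}$.
\begin{enumerate}[\rm (i)]
\item It holds $\|Q_{ij}^+(f,g)\|_{L^\infty}\le C[f][g]$, with $C$ independent of $a$ and $C_0$.
\item On every ball, $Q_{ij}^+(f,g)$ has a modulus of continuity that depends on $f$, $g$ only through $a$ and $C_0$.
\item The weights $w_i=(1+m_i|v|^2)e^{am_i|v|^2}$ satisfy $Q_{ij}^+(1/w_i,1/w_j)\le C_a/w_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
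By approximation, it suffices to prove (i) and (ii) for $f,g\in C_c^\infty$. Let $\alpha=2m_j/(m_i+m_j)$. We write $\sigma$ as the reflection of $(v-v^*)/r$ in the plane $\omega^\perp$, and $v^*=v+s\omega+z$ with $z\perp\omega$. Then $r\,d\sigma=|s|d\omega/(2\pi)$, where $d\omega$ is the surface measure, $v'=v+\alpha s\omega$, and $v'^*=v+(\alpha-1)s\omega+z$. Hence,
\begin{equation}\label{radon}
  Q_{ij}^+(f,g)(v)=\frac{b_{ij}}{2\pi}\int_{\S^2}\int_\R|s|f(v+\alpha s\omega)\,
  \mathcal Rg\big(\omega,v\cdot\omega+(\alpha-1)s\big)dsd\omega,
\end{equation}
where $\mathcal Rg(\omega,t)=\int_{z\cdot\omega=t}g=(2\pi)^{-1}\int_\R e^{\mathrm i\xi t}\widehat g(\xi\omega)d\xi$. The functions
$$
  X(\omega)=\int_\R s^2|f(v+\alpha s\omega)|ds,\qquad Y(\omega)=\int_\R\xi^2|\widehat g(\xi\omega)|^2d\xi
$$
satisfy $\int Xd\omega=C\|f\|_{L^1}$ and $\int Yd\omega=C\|g\|_{L^2}^2$. For all $R>0$,
$$
  \int_\R|s||f(v+\alpha s\omega)|ds\le R^2\|f\|_{L^\infty}+\frac XR,\qquad
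  \sup_t|\mathcal Rg(\omega,t)|\le R\|g\|_{L^1}+\Big(\frac YR\Big)^{1/2}.
$$
After optimizing in $R$, the right-hand sides become $C\|f\|_{L^\infty}^{1/3}X^{2/3}$ and $C\|g\|_{L^1}^{1/3}Y^{1/3}$. H\"older's inequality in $\omega$ and $\|g\|_{L^2}^2\le\|g\|_{L^1}\|g\|_{L^\infty}$ give (i).

Let $v$ stay in a ball. The frequencies $|\xi|>R$ contribute at most $CR^{-1/2}$ to \eqref{radon}. The remaining part of $\mathcal Rg$ is bounded and Lipschitz continuous in $(\omega,t)$ with a constant $C_R$. In the variable $v'=v+\alpha s\omega$, its contribution has the form $\int f(v')k_R(v,v')dv'$ with $|\na_vk_R|\le C_R(|v-v'|^{-1}+|v-v'|^{-2})$. It is therefore Lipschitz continuous, uniformly in $f$ and $g$. This shows (ii).

Finally,
$$
  \frac{w_i(v)}{w_i(v')w_j(v'^*)}=\frac{(1+m_i|v|^2)e^{-am_j|v^*|^2}}{(1+\tau\E)(1+(1-\tau)\E)}
  \le\frac{2e^{-am_j|v^*|^2}}{1+\min(\tau,1-\tau)m_i|v|^2}.
$$
By \eqref{ang1} with $t=1/(1+|v|)$, the average in $\sigma$ is at most $Ce^{-am_j|v^*|^2}/(1+|v|)$. Multiplying by $r$ and integrating in $v^*$ gives (iii).
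\end{proof}

\begin{lemma}[Transport equation]\label{lem.tr}
Let $f\in C(I;L^1)$ satisfy $0\le f_i\le C_0e^{-a|v|^2}$ and $\nu_i(f)\ge c_0>0$. Let $\varphi\ge0$ and $|\varphi|+|\na\varphi|\le C_0$ for $v_1\ne0$, and let $\zeta\in[0,1]$, with $\zeta=1$ if $L=\infty$. The bounded solution to
\begin{equation}\label{tr}
  v_1\pa_xF_i+\zeta\nu_i(f)F_i=\zeta Q_i^+(f)
\end{equation}
with inflow $\varphi$ satisfies $0\le F_i(x,v)\le\max\{\varphi_i(v),\sup_{x'}(Q_i^+(f)/\nu_i(f))(x',v)\}$. On $I\times\{|v_1|\ge\delta,\,|v|\le1/\delta\}$, it has a modulus of continuity depending only on $\delta$, $a$, $c_0$, $C_0$.
\end{lemma}

\begin{proof}
For $v_1>0$,
\begin{equation}\label{duh}
  F_i(x,v)=\varphi_i(v)e^{-\frac{\zeta}{v_1}\int_0^x\nu_i}
  +\frac\zeta{v_1}\int_0^xe^{-\frac\zeta{v_1}\int_{x'}^x\nu_i}Q_i^+(x',v)dx',
\end{equation}
and for $v_1<0$, we integrate from $L$ instead. The upper bound follows, and \eqref{tr} then bounds $\pa_xF_i$. The function $\nu_i$ is Lipschitz continuous in $v$. Thus, on the given set, the exponentials and their $v$-gradients are bounded by $Ce^{-c\zeta|x-x'|}$. We conclude with Lemma \ref{lem.gain} (ii).
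\end{proof}

\subsection{The entropy flux}

With the usual abbreviations, the entropy production is
$$
  D(f)=\frac14\sum_{i,j}b_{ij}\int r\,(f_i'f_j'^*-f_if_j^*)\log\frac{f_i'f_j'^*}{f_if_j^*}\,dvdv^*d\sigma\in[0,\infty].
$$
The integrand is zero if both products vanish and $+\infty$ if only one of them does. We use the classical equality case of the $H$-theorem: if $f\ge0$ is nonzero, axisymmetric, and bounded by a Gaussian, and $D(f)=0$, then $f=M_U$ for some state $U$. Indeed, the terms $i=j$ force each $f_i$ to be zero or Maxwellian \cite{CIP94,Vil02}, and the terms $i\neq j$ force a common velocity and temperature \cite{BrDa16,DJMZ16}.

\begin{lemma}[$H$-theorem]\label{lem.H}
For any solution $F$, the flux $J(F(x))$ is constant, and
$$
  \Phi(F(x_1))-\Phi(F(x_2))=\int_{x_1}^{x_2}D(F(x))dx\quad\mbox{for }x_1<x_2.
$$
\end{lemma}

\begin{proof}
The first claim expresses the conservation laws. For fixed $v$, \eqref{duh} shows that $F_i(\cdot,v)$ can vanish only on an initial segment of the characteristic, on which $Q_i^+=0$ a.e. Elsewhere,
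$$
  v_1\pa_x(F_i\log F_i-F_i)=Q_i^+\log F_i-\nu_iF_i\log F_i.
$$
The functions $F_i\log F_i$, $\nu_iF_i\log F_i$, and the positive part of $Q_i^+\log F_i$ are bounded by Gaussians. Integration over $[x_1,x_2]\times\R^3$ therefore shows that $Q_i^+\log F_i$ is integrable. This justifies the symmetrization which turns $-\sum_i\int Q_i\log F_idv$ into $D(F)$.
\end{proof}

Let $h(a|b)=a\log(a/b)-a+b\ge0$. For a flux $J$ and a state $U$ with positive densities, we define
\begin{align*}
  A_J(u)&=E-2Pu+qu^2,\\
  \Psi_J(U)&=\sum_i\Gamma_i\log\Big(\rho_i\Big(\frac{m_i}{2\pi\theta}\Big)^{3/2}\Big)-\frac{A_J(u)}{2\theta}-\rho u.
\end{align*}
If $J=J(f)$, then $A_J(u)=\sum_im_i\int v_1|v-ue_1|^2f_idv$, and consequently,
\begin{equation}\label{rel}
  \Phi(f)=\Psi_J(U)+\sum_i\int v_1h(f_i|M_{U,i})dv.
\end{equation}
Suppose that a solution of length $L<\infty$ has the inflow $tM_W$ at $x=0$ and $M_{\widetilde U}$ at $x=L$, where $t\ge0$ and $\widetilde\rho_i>0$. Then Lemma \ref{lem.H} and \eqref{rel} yield
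\begin{equation}\label{sand}
  \Psi_J(\widetilde U)\le\Phi(F(x))\le\Psi_J(W)+C\,h(t|1).
\end{equation}
For a layer with far field $U$, the same holds with $\Phi(U)$ on the left-hand side.

Assume that $\Gamma_1,\ldots,\Gamma_n$, $u$, and $A_J(u)$ are all positive or all negative. With $\eta(z)=z-1-\log z\ge0$, we can write
\begin{equation}\label{PsiG}
  \Psi_J(U)=G_J(u)-\sum_i\Gamma_i\,\eta\Big(\frac{\rho_iu}{\Gamma_i}\Big)-\frac32\Gamma\,\eta\Big(\frac{A_J(u)}{3\Gamma\theta}\Big),
\end{equation}
where
\begin{equation}\label{G}
\begin{aligned}
  G_J(u)&=\sum_i\Gamma_i\Big(\log\frac{\Gamma_i}{u}+\frac32\log\frac{3\Gamma m_i}{2\pi A_J(u)}-\frac52\Big),\\
  G_J'(u)&=-\frac{\Gamma}{uA_J(u)}(4qu^2-5Pu+E).
\end{aligned}
\end{equation}
The function $G_J(u)$ extends continuously to the case that some, but not all, $\Gamma_i$ vanish. If $J=J(U)$, then $A_J(u)=3\Gamma\theta$ and $\Phi(U)=G_J(u)$. For conjugate states, $qE>P^2$, so $A_J$ has no zero, and \eqref{RH} and \eqref{G} give
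\begin{equation}\label{order}
  \Phi(U)>\Phi(\widehat U)\quad\mbox{if }u<0\mbox{ and }1/\sqrt5<\Ma(U)<1.
\end{equation}

\begin{lemma}\label{lem.P}
Let $f\ge0$ be bounded by a Gaussian, with flux $J$, and let $f=tM_W$ for $v_1>0$, where $0<t\le1$. Then, for all $\eps\in(0,1]$,
$$
  |P-t|\le\eps^{-1}\big(\Psi_J(tW)-\Phi(f)\big)+C\eps.
$$
\end{lemma}

\begin{proof}
We use Young's inequality $\xi(a-b)\le h(a|b)+b(e^\xi-1-\xi)$ with $a=f_i$, $b=tM_{W,i}$, and $\xi=\pm\eps m_i|v_1|$. We multiply by $|v_1|$, integrate over $\{v_1<0\}$, sum over $i$, and apply \eqref{rel}.
\end{proof}

\section{Uniform estimates}\label{sec.apr}

Let $K\ge1$. A solution of length $L\in[0,\infty]$ is called {\em $K$-admissible} if
\begin{enumerate}
\item[(H1)] its inflow satisfies $|\varphi|+|\na\varphi|\le Ke^{-|v|^2/K}$ for $v_1\ne0$;
\item[(H2)] its flux satisfies $|J|\le K$ and $|\Gamma|,P,|E|\ge1/K$;
\item[(H3)] $|\Phi(F(x))|\le K$ for all $x$.
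\end{enumerate}
In this section, the constants depend on $K$, $n$, $m_i$, and $b_{ij}$. They depend neither on $L$ nor on the Gaussian bound in the definition of a solution.

\begin{proposition}\label{prop.apr}
There exist $a,c,C>0$ such that every $K$-admissible solution satisfies
$$
  \nu_i(F)\ge c(1+|v|),\qquad F_i+Q_i^+(F)\le Ce^{-2am_i|v|^2}.
$$
\end{proposition}

We write $N_l(x)=\sum_i\int|v|^lF_idv$ and, in this section only, $\rho=N_0$. The Cauchy--Schwarz inequality gives $\Gamma^2\le C\rho P$, so that $\rho\ge\rho_0>0$. For $L=0$, the proposition follows directly from this bound and (H1). Let $L>0$ from now on. Each $\nu_i$ is comparable to
\begin{equation}\label{nubar}
  \bar\nu(x,v):=\sum_j\int|v-v^*|F_j^*dv^*\ge|\rho v-\Gamma e_1|,
\end{equation}
where we used (A3). As in \cite{ArNo98,ArNo00a}, we rescale the space variable by the mass. In the variable $y=\int_0^x\rho\,dx'$, equation \eqref{BE} becomes $v_1\pa_yF_i=Q_i(F)/\rho$.

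\subsection{Local moment estimates}

\begin{lemma}\label{lem.loc}
For every $l\ge2$, the integral of $N_l$ over any $y$-interval of length at most one is bounded by a constant $C_l$. Moreover, $\sum_i\int|v_1||v|^2F_idv\le C$ for all $y$.
\end{lemma}

\begin{proof}
We fix an integer $k\ge l$ so large that the first integral in \eqref{ang2} is at most $1/2$. The constants below may depend on $k$. We have
$$
  r\Big(\frac12\E^k-(m_i|v|^2)^k-(m_j|v^*|^2)^k\Big)\le-c\big(|v|^{2k+1}+|v^*|^{2k+1}\big)+C\min(|v|,|v^*|)^{2k+1}.
$$
Indeed, this holds without the last term if the ratio of the smaller to the larger speed is small, and otherwise by homogeneity. Let $Z_\delta=\{|v_1|\le\delta|v|\}$ with $\delta\le1/2$, and let $N_l^\delta$ be the moment restricted to this set. Since
$$
  \min(|v|,|v^*|)^{2k+1}\le|v^*|^{2k+1}1_{Z_\delta}(v^*)+\delta^{-2}(v_1^*)^2|v|^{2k-1},
$$
the symmetrized form of \eqref{weak} and the bound on $P$ give
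\begin{equation}\label{pov}
  \sum_i\int Q_i(F)(m_i|v|^2)^kdv\le-c_1\rho N_{2k+1}+C_1\rho N_{2k+1}^\delta+C\delta^{-2}N_{2k-1}.
\end{equation}

Next, we show that collisions remove particles from $Z_\delta$. Let $d\in\{1,2k\}$. If $v'\in Z_\delta$, then $|v_1'|\le C\delta\E^{1/2}$, so \eqref{ang1} yields $r\int|v'|^d1_{Z_\delta}(v')d\sigma\le C\delta\E^{(d+1)/2}$. Furthermore, $\bar\nu\ge\rho|v_\perp|\ge\rho|v|/2$ on $Z_\delta$ by \eqref{nubar}. Therefore,
\begin{equation}\label{cone}
  \sum_i\int_{Z_\delta}Q_i(F)|v|^ddv\le C_2\delta\rho N_{d+1}-c_2\rho N_{d+1}^\delta.
\end{equation}
The constants $c_1,C_1,c_2,C_2$ are independent of $\delta$. We set $B=C_1/c_2$, choose $\delta$ such that $BC_2\delta\le c_1/2$ and $C_2\delta\le c_2/2$, and define
$$
  Y=\sum_i\int v_1\chi_iF_idv,\qquad\chi_i=(m_i|v|^2)^k+\big(B|v|^{2k}+|v|\big)1_{Z_\delta}.
$$
It holds $N_2\le N_2^\delta+C\delta^{-2}$ and, by H\"older's inequality and $\rho\ge\rho_0$, $N_{2k-1}/\rho\le CN_{2k+1}^{(2k-1)/(2k+1)}$. Adding \eqref{pov} and \eqref{cone}, we arrive at
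\begin{equation}\label{Y}
  \frac{dY}{dy}\le C-c(N_2+N_{2k+1})\le C-c'|Y|.
\end{equation}
Thus, $dY/dy\le-1$ wherever $|Y|$ exceeds a certain constant. Since $\chi_i\ge0$, (H1) gives $Y\le C$ at the left end point, and hence everywhere. If $L<\infty$, (H1) gives $Y\ge-C$ at the right end point, and hence everywhere. If $L=\infty$, the lower bound holds since otherwise $Y\to-\infty$, while $Y$ is bounded. Integrating \eqref{Y} and using $N_l\le N_2+N_{2k+1}$ proves the first claim.

The functions $Y_\pm=\sum_i\int_{\pm v_1>0}|v_1||v|^2F_idv$ satisfy $Y_\pm+|dY_\pm/dy|\le CN_3$. Within distance one of the left end point, $Y_+$ is thus bounded by means of (H1). At any other point $y$, it is bounded by comparison with its mean over $[y-1,y]$. The argument for $Y_-$ is symmetric.
\end{proof}

\begin{lemma}\label{lem.nu}
There exist $\delta_0,R_0,c>0$ such that $\bar\nu\ge c(1+\rho|v|)$ for all $x$ and all $v$ outside of $V_0=\{|v_1|\ge\delta_0,\ |v|\le R_0\}$.
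\end{lemma}

\begin{proof}
By \eqref{nubar}, $\rho|v|\le\bar\nu+K$. So it is sufficient to show that $\bar\nu\ge c$, and this is true for $|v|>R_0:=2K/\rho_0$. For $|v|\le R_0$, Lemma \ref{lem.loc} gives
$$
  (P-qv_1)^2=\Big(\sum_jm_j\int v_1^*(v_1^*-v_1)F_j^*dv^*\Big)^2
  \le C\bar\nu\sum_j\int(v_1^*)^2|v^*-v|F_j^*dv^*\le C\bar\nu.
$$
The left-hand side is at least $1/(2K)^2$ if $|v_1|<\delta_0$ and $\delta_0$ is small.
\end{proof}

\subsection{Pointwise moment estimates}

\begin{lemma}\label{lem.mom}
There exist $a,C>0$ such that $\sum_i\int e^{2am_i|v|^2}F_idv\le C$ for all $x$.
\end{lemma}

\begin{proof}
Let $S_k(y)=\sum_i\int(m_i|v|^2)^kF_idv$ for integers $k\ge0$.

{\em Step 1: An integral inequality.} For $v\notin V_0$, we have $\nu_i/\rho\ge c|v|$. Since $|v|/|v_1|\ge1$,
$$
  \frac{e^{-c|v||y|/|v_1|}}{|v_1|}\le\frac{C\K(y)}{|v_1|^{1/4}|v|^{3/4}},\qquad\K(y):=|y|^{-3/4}e^{-c|y|/2}.
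$$
Hence, \eqref{duh} implies that
$$
  F_i(y,v)\le\varphi_i(v)+\frac{C}{|v_1|^{1/4}|v|^{3/4}}\int\K(y-y')\frac{Q_i^+(y',v)}{\rho(y')}dy',\quad v\notin V_0.
$$
The mass in $V_0$ is at most $CP/\delta_0^2$. We multiply by $(m_i|v|^2)^k$, use \eqref{weak} and \eqref{ang2}, and expand $\E^k$. With $C$ independent of $k$, and all functions extended by zero, this leads to
\begin{equation}\label{Sk}
  S_k\le C^{k+1}k!+\frac{C}{(k+1)^{1/6}}\,\K*\bigg(\frac1\rho\sum_{l=0}^k\binom klS_lS_{k-l}\bigg).
\end{equation}
As $S_lS_{k-l}\le\rho S_k$, we have in particular $S_k\le C_k(1+\K*S_k)$.

Suppose that $\{S_k>R\}$ meets every unit interval in a set of measure at most $\eps$. Then $\K*S_k\le CR+C\eps^{1/4}\sup S_k$. The supremum is finite, so it can be absorbed if $\eps=\eps_k$ is small, and $\sup S_k\le C_k(1+R)$. For $k\ge1$, a suitable $R$ is provided by Lemma \ref{lem.loc} and Chebyshev's inequality. Thus, $S_k\le C_k$ for $k\ge1$.

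{\em Step 2: The density.} We know that $N_2+N_4\le C$, while $N_3\ge c|E|\ge c$. The regions $|v|<r_0$ and $|v|>1/r_0$ contribute at most $Cr_0$ to $N_3$. We fix a small $r_0$ and infer that, at each point $y$, there is a species $i$ with $\int_{|v|\ge r_0}|v|F_idv\ge c$. The total mass in $\{|v|>r_0/2\}$ is bounded. So, if $\rho(y)$ is large, there is a species $j$ with $\int_{|v|\le r_0/2}F_jdv\ge c\rho$. Let
$$
  \Omega=\{(v,v^*,\sigma):|v|\ge r_0,\ |v^*|\le r_0/2,\ \min(\tau,1-\tau)\ge\tau_0\},
$$
where, by \eqref{ang1}, $\tau_0>0$ can be fixed such that the last condition holds with probability at least $1/2$. On $\Omega$, both $|v'|$ and $|v'^*|$ are bounded from below. Consequently,
$$
  X:=\int_\Omega rF_iF_j^*dvdv^*d\sigma\ge c\rho,\qquad X':=\int_\Omega rF_i'F_j'^*dvdv^*d\sigma\le CN_2^2\le C.
$$
The function $(X-X')\log(X/X')$ is convex and homogeneous of degree one. Jensen's inequality therefore gives $D(F)\ge c\rho\log\rho$ for large $\rho$. By Lemma \ref{lem.H} and (H3), $\int D(F)dx\le2K$. Since $dy=\rho\,dx$, the set $\{y:\rho>R\}$ has measure at most $C/\log R$ for large $R$. Now Step 1 applies to $k=0$ and shows that $\rho\le C$.

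{\em Step 3: Summation.} We sum the moments as in \cite{Bob97}. Let $z_k=(k+1)^2\sup S_k/k!$. Since $\sum_{l=0}^k(l+1)^{-2}(k-l+1)^{-2}\le C(k+1)^{-2}$, inequality \eqref{Sk} gives
$$
  z_k\le C^{k+1}+C(k+1)^{-1/6}\Big(z_k+\max_{0<l<k}z_lz_{k-l}\Big).
$$
Thus, there exist $k_0$ and $B$ such that $z_k\le B^k$ for $1\le k<k_0$ and $z_k\le\frac12B^k+\frac12\max_{0<l<k}z_lz_{k-l}$ for $k\ge k_0$. By induction, $z_k\le B^k$ for all $k\ge1$, and the lemma follows for $2aB<1$.
\end{proof}

\subsection{The collision frequency and the Gaussian bound}

\begin{proof}[Proof of Proposition \ref{prop.apr}]
The number $\nu_*=\inf_{x,v}\bar\nu$ is positive, because $F$ is bounded and $\rho\ge\rho_0$. We claim that $\nu_*\ge c$, and we may assume that $\nu_*$ is small. By Lemmas \ref{lem.gain} (i), \ref{lem.tr}, and \ref{lem.mom}, $X=\max_i\sup F_i$ satisfies $X\le K+CX^{2/3}/\nu_*$. Hence, $X\le C\nu_*^{-3}$.

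We choose $(x_0,v_0)$ with $\bar\nu(x_0,v_0)\le2\nu_*$ and set $f=F(x_0)$. By Lemma \ref{lem.nu}, $v_0\in V_0$. Suppose that $v_{0,1}\ge\delta_0$. The ball of radius $4\nu_*/\rho_0$ around $v_0$ carries a mass of at least $\rho_0/2$, and $v_1\ge\delta_0/2$ in this ball. By Jensen's inequality,
$$
  \sum_i\int_{v_1>0}v_1f_i\log_+f_i\,dv\ge c\log(1/\nu_*)-C.
$$
For $v_1<0$, we have $|v_1|\le|v-v_0|$, so that
$$
  \sum_i\int_{v_1<0}|v_1|f_i\log_+f_i\,dv\le2\nu_*\log_+X\le C.
$$
The other terms in $\Phi(f)$ are bounded by Lemma \ref{lem.mom}, since $f_i\log(1/f_i)\le|v|f_i+e^{-|v|}$. Thus, $\Phi(f)\ge c\log(1/\nu_*)-C$. If $v_{0,1}\le-\delta_0$, the same bound holds for $-\Phi(f)$. Now (H3) proves the claim, and \eqref{nubar} gives $\nu_i\ge c(1+|v|)$.

We decrease $a$ such that $2am_i\le1/K$ for all $i$. The weights $\omega_i=\min(e^{2am_i|v|^2},R)$, $R\ge1$, satisfy $\omega_i(v)\le\omega_i(v')\omega_j(v'^*)$. With $X_R=\max_i\sup\omega_iF_i<\infty$, Lemmas \ref{lem.gain} (i) and \ref{lem.mom} give
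$$
  \omega_iQ_i^+(F)\le\sum_jQ_{ij}^+(\omega_iF_i,\omega_jF_j)\le CX_R^{2/3}.
$$
By Lemma \ref{lem.tr}, $X_R\le K+CX_R^{2/3}$. So $X_R\le C$, and we let $R\to\infty$.
\end{proof}

\subsection{Passage to the half-space}

\begin{lemma}\label{lem.lim}
Let $F^k$ be $K$-admissible solutions of lengths $L_k\in(0,\infty]$, $L_k\to\infty$, with inflow $t_kM_W$ at $x=0$. Suppose that $t_k\to t$, $J(F^k)\to J$, and $\inf_x\Phi(F^k(x))\ge\Phi_k\to\Phi_0$. Then there exists a layer with inflow $tM_W$ whose far field satisfies $J(U)=J$ and $\Phi(U)\ge\Phi_0$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop.apr} and Lemma \ref{lem.tr}, a subsequence converges locally uniformly on $[0,\infty)\times\{v_1\ne0\}$, under a common Gaussian bound. Then $\nu_i$, $Q_i^+$, $J$, and $\Phi$ converge as well. The limit $F$ is a $K$-admissible solution of infinite length with flux $J$ and $\Phi(F(x))\ge\Phi_0$.

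Let $x_m\to\infty$. For the same reason, a subsequence of $F(x_m+\cdot)$ converges on $[0,1]\times\{v_1\neq0\}$ to some $F^\infty\in C([0,1];L^1)$. Since $\int_0^\infty D(F)dx\le2K$, Fatou's lemma shows that $D(F^\infty(x))=0$ for a.e.\ $x$. So $F^\infty(x)$ is a Maxwellian with flux $J$ for a.e.\ $x$. There are at most two of them, as $\Gamma\ne0$, and by continuity, $F^\infty(0)$ is one of them. Thus, the $L^1$ distance from $F(x)$ to a set of at most two points tends to zero. Being continuous, $F(x)$ converges to one of these points.
\end{proof}

\section{A continuation principle}\label{sec.cont}

We recall the Leray--Schauder continuation theorem \cite{LeSc34,Maw99}. Let $\Omega$ be a bounded open subset of a Banach space, and let $\mathcal T$ be continuous and compact on $\overline\Omega\times[s_0,s_1]$. Suppose that $\mathcal T(\cdot,s_0)$ has no fixed point on $\pa\Omega$ and that $\deg(\mathrm{Id}-\mathcal T(\cdot,s_0),\Omega,0)\ne0$. Then a connected set of fixed points joins $\{s=s_0\}$ to $\{s=s_1\}$ or to $\pa\Omega\times[s_0,s_1]$.

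Let $\A\subset\R^d$ be bounded and open. For $(\lambda,s)\in\overline\A\times[s_0,s_1]$, let $\varphi_{\lambda,s}\ge0$ be inflow data which satisfy (H1) uniformly and are continuous in $(\lambda,s,v)$ for $v_1\ne0$. Let $\Theta(J,\lambda,s)\in\R^d$ be continuous. We denote by $\Sigma_\ell$ the set of triples $(F,\lambda,s)$ such that $F$ is a solution of length $\ell$ with inflow $\varphi_{\lambda,s}$ and $\Theta(J(F),\lambda,s)=0$.

\begin{lemma}\label{lem.cont}
Let $0<L<\infty$. Assume that
\begin{enumerate}[\rm (i)]
\item for some $K$, all solutions in $\Sigma_\ell$, $0\le\ell\le L$, are $K$-admissible;
\item none of them has $s=s_0$ and $\lambda\in\pa\A$;
\item the map $\lambda\mapsto\Theta(J(\varphi_{\lambda,s_0}),\lambda,s_0)$ has nonzero Brouwer degree on $\A$.
\end{enumerate}
Then $\Sigma_L$ contains a set, connected in $C([0,L];L^1)\times\R^{d+1}$, which meets both $\{s=s_0\}$ and $\{s=s_1\}\cup\{\lambda\in\pa\A\}$.
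\end{lemma}

\begin{proof}
Let $w_i$ be the weights from Lemma \ref{lem.gain} (iii) with $a$ small. By Proposition \ref{prop.apr}, there exist $c_0,\Lambda>0$ such that $w_i\varphi_{\lambda,s,i}\le\Lambda$ for all parameters, and all solutions in (i) satisfy
\begin{equation}\label{inside}
  w_iF_i\le\Lambda,\qquad\nu_i(F)\ge2c_0(1+|v|),\qquad w_iQ_i^+(F)\le\tfrac12\Lambda\nu_i(F).
\end{equation}
Let $\mathcal X$ be the space of axisymmetric functions in $C([0,L];L^1(\R^3)^n)$, and let $\mathcal X_0$ be an open ball around the origin with radius larger than the norm of $(\Lambda/w_i)_i$. For $F\in\mathcal X$, we set $\bar F_i=\min(\max(F_i,0),\Lambda/w_i)$.

The maps $F\mapsto\nu_i(\bar F)/(1+|v|)$ and $F\mapsto w_iQ_i^+(\bar F)/(1+|v|)$ are continuous from $\mathcal X$ to $L^\infty_{x,v}$. For the second map, this follows from Lemma \ref{lem.gain} (i) for bounded $v$ and from Lemma \ref{lem.gain} (iii) for large $v$. Hence, the set
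$$
  \mathcal O=\Big\{F\in\mathcal X_0:\ \inf_{i,x,v}\frac{\nu_i(\bar F)}{1+|v|}>c_0,\ \
  \sup_{i,x,v}\frac{w_iQ_i^+(\bar F)}{\nu_i(\bar F)}<\Lambda\Big\}
$$
is open. For $F\in\overline{\mathcal O}$ and $\zeta\in[0,1]$, let $T$ be the solution to \eqref{tr} with $f=\bar F$ and inflow $\varphi_{\lambda,s}$, and define
$$
  \mathcal T_\zeta(F,\lambda,s)=\big(T,\ \lambda-\Theta(J(\bar F(0)),\lambda,s)\big).
$$
By Lemma \ref{lem.tr}, $0\le T_i\le\Lambda/w_i$, and the functions $T$ form a precompact subset of $\mathcal X$. By \eqref{duh} and dominated convergence, $\mathcal T$ is continuous in $(\zeta,F,\lambda,s)$.

A fixed point satisfies $F=\bar F$. After rescaling $x$, it is an element of $\Sigma_{\zeta L}$. By \eqref{inside}, $F\notin\pa\mathcal O$. In view of (ii), the degree on $\mathcal O\times\A$ at $s=s_0$ is therefore independent of $\zeta$.

For $\zeta=0$, the map $\mathrm{Id}-\mathcal T_0$ equals $(F-\varphi_{\lambda,s_0},\Theta(J(\bar F(0)),\lambda,s_0))$. It is defined on $\overline{\mathcal X_0}\times\overline\A$, and all its zeros lie in $\mathcal O\times\A$. So we may replace $\mathcal O$ by $\mathcal X_0$. We deform $\bar F(0)$ linearly into $\varphi_{\lambda,s_0}$, which does not change the zeros. Then we deform the first component linearly into $F$. No zero reaches the boundary, and we obtain the product of the identity with the map in (iii). Thus, the degree is nonzero, and the continuation theorem applies to $\mathcal T_1$.
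\end{proof}

\section{Condensation}\label{sec.cond}

If $f\ge0$ is nonzero and vanishes for $v_1>0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
  P^2<qE.
\end{equation}
By \eqref{RH}, such a function cannot have the flux of a state with $\Ma\le1/\sqrt5$. This provides the starting point for the continuation.

\subsection{Continuation along a path of states}

\begin{proposition}\label{prop.cond}
Let $U_s$, $s\in[0,1]$, be a continuous path of states with $u_s<0$ and $\Ma(U_s)\le1$, and let $t_s\ge0$ be continuous. Assume that $t_0=0$ and $\Ma(U_0)<1/\sqrt5$, and that for no $s\in[0,1]$ there is a layer with inflow $t_sM_W$ and far field $U_s$. Then:
\begin{enumerate}[\rm (i)]
\item for some $t>t_1$, there is a layer with inflow $tM_W$ and far field $U_1$;
\item if $\Ma(U_1)>1/\sqrt5$, there is a layer with inflow $t_1M_W$ and flux $J(U_1)$.
\end{enumerate}
\end{proposition}

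\begin{proof}
{\em Step 1: The slab problem.} Let $\widetilde u_s=u_s$ for $s\in[0,1]$. For (ii), we extend the path to $s\in[1,2]$ by keeping $U_s=U_1$ and $t_s=t_1$ fixed, while $\widetilde u_s$ moves linearly from $u_1$ to $2P/q<0$. Here, $P$ and $q$ belong to $U_1$.

For large $L$, let $J_s$ be the flux of the state obtained from $U_s$ by adding $1/L$ to every density. Then all $\Gamma_i$ are negative, and $J_s\to J(U_s)$ uniformly as $L\to\infty$. Moreover, $A_{J_s}(\widetilde u_s)\le-c<0$. Indeed, this quantity equals $3\Gamma\theta_s$ for $s\le1$, and for $s\ge1$ we have $q<0$ and $qE-P^2\ge c$.

The unknown parameter is $\lambda=(\lambda_0,\widetilde\rho_1,\ldots,\widetilde\rho_n,\widetilde\theta)\in[0,\infty)^{n+1}\times(0,\infty)$. We set $t=t_s+\lambda_0$ and $\widetilde U=(\widetilde\rho_1,\ldots,\widetilde\rho_n,\widetilde u_s,\widetilde\theta)$, and we choose
$$
  \varphi_{\lambda,s}=tM_W1_{\{v_1>0\}}+M_{\widetilde U}1_{\{v_1<0\}},\qquad\Theta(J,\lambda,s)=J-J_s.
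$$

{\em Step 2: Bounds on the parameters.} Consider a solution of any finite length with this inflow and flux $J_s$. The momentum flux at $x=0$ gives $t\le2P$. Since $\Gamma_i<0$, we have $\widetilde\rho_i>0$. By \eqref{sand} and \eqref{PsiG},
\begin{equation}\label{condent}
  G_{J_s}(\widetilde u_s)+\sum_i|\Gamma_i|\eta\Big(\frac{\widetilde\rho_i\widetilde u_s}{\Gamma_i}\Big)
  +\frac32|\Gamma|\eta\Big(\frac{A_{J_s}(\widetilde u_s)}{3\Gamma\widetilde\theta}\Big)\le\Phi(F(x))\le C.
\end{equation}
The first term is bounded, $\eta(z)\ge z/2-1$, and $\eta(z)\to\infty$ as $z\to0$. Hence, there exists $R$, independent of $L$ and of the length, such that $\lambda_0<R$, $\widetilde\rho_i<R$, and $1/R<\widetilde\theta<R$. We take $\A=(0,R)^{n+1}\times(1/R,R)$.

All solutions are $K$-admissible with $K$ independent of $L$, and they can meet $\pa\A$ only at $\lambda_0=0$. For $s=0$, this would mean that $t=0$, which is excluded by \eqref{CS}.

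{\em Step 3: The degree.} Let $s=0$, so that $t=\lambda_0$. We write $\rho$, $u$, $\theta$, $\Gamma$, $q$, $P$ for the quantities belonging to $J_0$. The function $f=M_{\widetilde U}1_{\{v_1<0\}}$ satisfies
$$
  A_{J(f)}(u)=\sum_i\Gamma_i(f)\beta_i(\widetilde\theta),
$$
where $\beta_i$ is the mean of $m_i|v-ue_1|^2$ with respect to the probability density proportional to $|v_1|f_i$. The derivative $\beta_i'$ is a positive multiple of the variance. Furthermore, $\beta_i\ge2\widetilde\theta$, and $\beta_i\to0$ as $\widetilde\theta\to0$, because $u<0$. Thus, $(\widetilde\rho_i,\widetilde\theta)\mapsto(\Gamma_i(f),A_{J(f)}(u))$ is a diffeomorphism from $(0,\infty)^{n+1}$ onto $(-\infty,0)^{n+1}$.

We replace the component $E$ of $J$ by $A_J(u)$, which is an invertible linear change. The wall contributes nonnegative amounts to $\Gamma_i$ and $A_J(u)$. So, for each $t\ge0$, the $n+1$ equations for $\Gamma_i$ and $A_J(u)$ have a unique and nondegenerate solution $f=f_t$. Using these $n+1$ components of $\Theta$ and $t$ as coordinates, we see that the degree equals, up to the sign, the degree of the scalar function
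$$
  t\mapsto P(f_t)+t/2-P\quad\mbox{on }(0,R).
$$
This function is positive for $t\ge2P$ and has no zero in $[R,\infty)$. We claim that it is negative at $t=0$. Let $\rho_f$ be the total mass of $f=f_0$. Integration by parts, based on $m_i(v-ue_1)M_{\widetilde U,i}=-\widetilde\theta\,\na M_{\widetilde U,i}$, gives
\begin{equation}\label{ibp}
  \Gamma(f)<u\rho_f,\quad P(f)=q(f)u+\widetilde\theta\rho_f,\quad
  A_{J(f)}(u)=\widetilde\theta\big(4\Gamma(f)-u\rho_f\big).
\end{equation}
Here, $\Gamma(f)=\rho u$, $q(f)=q$, and $A_{J(f)}(u)=3\rho u\theta$. The first relation shows that $\rho_f<\rho$, and then the third one shows that $\widetilde\theta<\theta$. Hence, $P(f_0)<qu+\rho\theta=P$, and the degree is $\pm1$.

{\em Step 4: Conclusion.} Lemma \ref{lem.cont}, applied on $[0,1]$, gives for every large $L$ a solution of length $L$ with $\lambda_0=0$ or $s=1$. We let $L\to\infty$ along a sequence for which $(\lambda_0,s)$ converges. By \eqref{condent} and Lemma \ref{lem.lim}, there is a layer with inflow $(t_s+\lambda_0)M_W$ whose far field satisfies
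$$
  J(U)=J(U_s),\qquad\Phi(U)\ge G_{J(U_s)}(u_s)=\Phi(U_s).
$$
By \eqref{order}, $U=U_s$. Our assumption excludes $\lambda_0=0$. So $\lambda_0>0$ and $s=1$, which is (i).

For (ii), we apply Lemma \ref{lem.cont} on $[0,2]$. For any solution, the inflow $f$ at $x=L$ satisfies $|q(f)|\ge|q|$. The second identity in \eqref{ibp}, with $\widetilde u_s$ in place of $u$, then gives $P\ge q\widetilde u_s$. This fails for $s=2$ and large $L$. Hence, there is a solution with $\lambda_0=0$. We pass to the limit again. The limit of $s$ cannot lie in $[0,1]$, by the previous argument and our assumption. So it lies in $(1,2]$, and the layer has the inflow $t_1M_W$ and the flux $J(U_1)$.
\end{proof}

\subsection{Estimate of the critical Mach number}

We record a consequence of \eqref{sand}, Lemma \ref{lem.lim}, and \eqref{order}.

\begin{lemma}\label{lem.closed}
Let $t_k\to t$ and $U_k\to U$, where $u<0$ and $\Ma(U)\le1$. If there are layers with inflow $t_kM_W$ and far field $U_k$, there is a layer with inflow $tM_W$ and far field $U$.
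\end{lemma}

\begin{proof}
By \eqref{sand}, the layers are $K$-admissible for some $K$ and large $k$, and their entropy flux is at least $\Phi(U_k)$. The far field given by Lemma \ref{lem.lim} has the flux $J(U)$ and an entropy flux of at least $\Phi(U)$. By \eqref{order}, it equals $U$.
\end{proof}

\begin{lemma}\label{lem.Mc}
It holds $\Ma_c>1/\sqrt5$, and $\Ma_c>4/5$ for equal masses.
\end{lemma}

\begin{proof}
By \eqref{CS}, absorbed states satisfy $\Ma>1/\sqrt5$. By \eqref{scal}, they can be normalized to $\rho=\theta=1$. If $\Ma_c<1$, Lemma \ref{lem.closed} then shows that the infimum is attained by an absorbed state $U$. This proves the first claim.

Let the masses be equal, and let $f$ be the trace at $x=0$ of the corresponding layer. Species with $\rho_i=0$ have $f_i=0$ and can be omitted. By Lemma \ref{lem.H} and \eqref{rel}, applied with $\widehat U$,
$$
  \Phi(U)\le\Phi(f)\le\Phi(\widehat U)+\sum_i\int_{v_1>0}v_1M_{\widehat U,i}\,dv.
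$$
Let $z=\sqrt{5/3}\,\Ma(\widehat U)$. The relations in section \ref{sec.flux} give $p/\widehat p=(3z^2-1)/4$ and $\rho/\widehat\rho=4z^2/(z^2+5)$. Dividing by $|\Gamma|$, we obtain
$$
  \frac32\log\frac{3z^2-1}{4}-\frac52\log\frac{4z^2}{z^2+5}
  \le\frac1z\int_z^\infty(\xi-z)\frac{e^{-\xi^2/2}}{\sqrt{2\pi}}d\xi
  \le\frac{e^{-z^2/2}}{\sqrt{2\pi}\,z(1+z^2)}.
$$
In the last step, we used $\int_z^\infty e^{-\xi^2/2}d\xi\ge ze^{-z^2/2}/(1+z^2)$. The right-hand side decreases in $z$. The left-hand side increases, since its derivative is a positive multiple of $(3z^2-5)^2$.

If $\Ma(U)\le4/5$, then $z^2\ge91/33$ by \eqref{conj}. At $z^2=91/33$, the left-hand side equals $\frac32\log\frac{20}{11}-\frac52\log\frac{91}{64}>0.0168$, while the right-hand side is smaller than $0.0162$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.cond}]
By \eqref{scal}, $t\in S(U)$ if and only if there is a layer with inflow $t^{-1}M_W$ and far field $U$.

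(i) We apply Proposition \ref{prop.cond} (i) with $t_s=0$ to a path along which $\rho_i$ and $\theta$ are fixed and the speed increases from a small value to $|u|$. No state on this path is absorbed. Hence, $S(U)\ne\emptyset$. The momentum flux at the wall shows that $S(U)$ is bounded from below by $1/(2P)$. By Lemma \ref{lem.closed}, $S(U)$ is closed. By the same lemma, it is bounded, since $U$ is not absorbed.

(ii) Let $t>\max S(\widehat U)$. We take the path from (i) that ends at $t\widehat U$ and prolong it by keeping this state fixed, while $t_s$ increases from $0$ to $1$. A layer with inflow $t_sM_W$, $0<t_s\le1$, and far field $t\widehat U$ would give $t/t_s\in S(\widehat U)$, which is impossible. So Proposition \ref{prop.cond} (ii) yields a layer with inflow $M_W$ and flux $J(t\widehat U)$. Its far field is not $t\widehat U$, and hence it is $tU$.
\end{proof}

\section{Evaporation}\label{sec.evap}

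In evaporation, only one scalar condition can be imposed on the far field. We allow for an arbitrary condition on the flux.

\begin{proposition}\label{prop.evap}
Let $\Delta(q,P,E)$ be continuous on $\{q\ge0,\,P>0,\,E\ge0\}$ with $\Delta(0,1,0)<0$. Then there exists $U\in\B$ with $u>0$ whose flux satisfies $\Delta\le0$, with equality if $\Ma(U)<1$.
\end{proposition}

\begin{proof}
{\em Step 1: The slab problem.} The unknown parameter is $\lambda=(\widetilde\rho_1,\ldots,\widetilde\rho_n,\widetilde\theta)$. For $s\in[0,1]$, let $\widetilde U$ be the state with these densities and this temperature, whose velocity $\widetilde u\ge0$ is determined by $\Ma(\widetilde U)=s$. We choose
\begin{align*}
  \varphi_{\lambda,s}&=M_W1_{\{v_1>0\}}+M_{\widetilde U}1_{\{v_1<0\}},\\
  \Theta(J,\lambda,s)&=\big(\Gamma_1-\widetilde\rho_1\widetilde u,\ldots,\Gamma_n-\widetilde\rho_n\widetilde u,\ A_J(\widetilde u)-3\widetilde\rho\,\widetilde u\,\widetilde\theta\big).
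\end{align*}

{\em Step 2: Bounds on the parameters.} Consider a solution of finite length $\ell$ with $\Theta=0$ and $s>0$. By \eqref{duh}, $F_i(\ell,v)>0$ for $v_1>0$. If $\widetilde\rho_i=0$, this would give $\Gamma_i>0$, contradicting $\Theta=0$. Hence, all $\widetilde\rho_i$ and $\Gamma_i$ are positive. By \eqref{sand} and \eqref{PsiG},
\begin{equation}\label{evapent}
  G_J(\widetilde u)=\Psi_J(\widetilde U)\le\Phi(F(x))\le\Psi_J(W).
\end{equation}
Since $\sum_i\widetilde\rho_i\log(\widetilde\rho_i/\rho_{W,i})\ge\widetilde\rho\log\widetilde\rho$, it follows that
\begin{equation}\label{star}
  0\le\frac{\Psi_J(W)-G_J(\widetilde u)}{\Gamma}\le\frac52-\log\widetilde\rho+\frac32\log\widetilde\theta-\frac{E}{2\Gamma}.
\end{equation}
The constraints and $q\widetilde u^2=\frac53s^2\Gamma\widetilde\theta$ give
\begin{equation}\label{EG}
  \frac{E}{2\Gamma}=\Big(\frac32-\frac56s^2\Big)\widetilde\theta+\frac{P}{\widetilde\rho}.
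\end{equation}
Therefore,
$$
  \Big(\log\widetilde\rho+\frac P{\widetilde\rho}\Big)+\Big(\frac23\widetilde\theta-\frac32\log\widetilde\theta\Big)\le\frac52.
$$
The momentum flux at the wall satisfies $P\ge1/2$. Thus, there exists $R>1$, independent of $s$ and $\ell$, such that $P\le R$ and $\lambda$ belongs to
$$
  \A=\{\lambda:\widetilde\rho_i>0\mbox{ for all }i,\ 1/R<\widetilde\rho<R,\ 1/R<\widetilde\theta<R\}.
$$
By \eqref{EG}, the quantities $\Gamma$, $q$, and $E$ lie between $cs$ and $Cs$. By \eqref{evapent}, \eqref{star}, and Lemma \ref{lem.P} with $\eps=\sqrt s$, we have $|P-1|\le C\sqrt s$. We can therefore fix $s_0\in(0,1)$ such that $\Delta<0$ for all solutions with $s=s_0$. For $s\in[s_0,1]$, all solutions are $K$-admissible, with $K$ independent of the length.

{\em Step 3: The degree.} By Step 2 with $\ell=0$, the map $\lambda\mapsto\Theta(J(\varphi_{\lambda,s}),\lambda,s)$ has no zero on $\pa\A$ for $s\in(0,1]$. For $s=0$, its components are
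$$
  \frac{\rho_{W,i}-\widetilde\rho_i\widetilde\theta^{1/2}}{\sqrt{2\pi m_i}}\quad(1\le i\le n),\qquad
  4\sum_i\frac{\rho_{W,i}-\widetilde\rho_i\widetilde\theta^{3/2}}{\sqrt{2\pi m_i}}.
$$
The only zero is $\widetilde U=W$. It lies in $\A$ and is nondegenerate. So the degree is $\pm1$ for all $s$.

{\em Step 4: Conclusion.} By Lemma \ref{lem.cont}, for every $L$, a connected set of solutions joins $s=s_0$ to $s=1$. It contains a solution with $\Delta=0$, or a solution with $s=1$ and $\Delta<0$. One of the two cases occurs along a sequence $L\to\infty$, for which we may assume that $J$ and $\widetilde U$ converge. Lemma \ref{lem.lim} and \eqref{evapent} give $U\in\B$ with $u>0$, $\Delta\le0$, and $\Phi(U)\ge G_J(\widetilde u)$. In the first case, $\Delta=0$, and the proof is complete.

In the second case, we need to show that $\Ma(U)\ge1$. Suppose that $\Ma(U)<1$. The function
$$
  H(\xi)=A_J(\xi)-\tfrac95q\xi^2=E-2P\xi-\tfrac45q\xi^2
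$$
is strictly decreasing for $\xi>0$. It vanishes at $\widetilde u$, because $s=1$. Furthermore,
$$
  H(u)=\frac95qu^2\big(\Ma(U)^{-2}-1\big)>0,\qquad H\Big(\frac{5P}{8q}\Big)=E-\frac{25P^2}{16q}<0.
$$
Hence, $u<\widetilde u<5P/(8q)$. On $(u,\widetilde u]$, we thus have $A_J>0$ and, by \eqref{RH}, $4q\xi^2-5P\xi+E<0$. By \eqref{G}, $G_J(\widetilde u)>G_J(u)=\Phi(U)$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.evap}]
The upper bound is an entropy estimate of the kind derived for one species in \cite{BGH01,STG01}. Let $U\in\B$ with $u>0$, and let $z^2=\frac53\Ma(U)^2$. Then $E/\Gamma=\theta(5+z^2)$ and $P=\rho\theta(1+z^2)$. As in \eqref{star}, the inequalities $\Phi(U)\le\Psi_J(W)$ and $P\ge1/2$ give
$$
  \log\rho-\frac32\log\theta+\frac\theta2(5+z^2)\le\frac52,\qquad\rho\ge\frac1{2\theta(1+z^2)}.
$$
One of them is strict. Indeed, if $P=1/2$, then $F(0,v)=0$ for $v_1<0$, and \eqref{rel} gives $\Phi(U)<\Psi_J(W)$. We eliminate $\rho$ and minimize over $\theta$, the minimum being attained at $\theta=5/(5+z^2)$. This leads to
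$$
  (1+z^2/5)^{5/2}-2(1+z^2)<0.
$$
The left-hand side is convex in $z^2$, negative at $z^2=0$, and zero at $z^2=15$. Hence, $z^2<15$, which means that $\Ma(U)<3$.

Next, we apply Proposition \ref{prop.evap} with $\Delta=qE/P^2-\kappa(s)$. We obtain $U\in\B$ with $u>0$ and $\kappa(\Ma(U))\le\kappa(s)$, with equality if $U$ is subsonic. If $\Ma(U)\le1$, the monotonicity of $\kappa$ implies that $\Ma(U)=s$. If $\Ma(U)>1$, it implies that $\Ma(\widehat U)\le s$. In the latter case, $\Ma(U)<3$ and \eqref{conj} show that $s>\sqrt{3/11}$. This proves (i) and (iii), and (ii) is the case $s=1$.
\end{proof}

\section{The boundary Riemann problem}\label{sec.riem}

The variables $(\varrho,u,p)$ in \eqref{Euler} solve the Euler equations of a polytropic gas with exponent $5/3$, and the composition is transported with the velocity $u$. We recall the solution to the Riemann problem; see \cite[Chap.~18]{Smo94}.

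The states that can be placed to the left of $U_\infty$ across a 3-wave form a continuous curve $U^{(3)}(p)$, parametrized by the pressure $p>0$. The wave is a rarefaction for $p\le p_\infty$ and a shock for $p>p_\infty$. The velocity $u^{(3)}(p)$ is strictly increasing and tends to $+\infty$. The smallest speed $\xi^{(3)}(p)$ in the wave is continuous and strictly increasing, and
$$
  u^{(3)}<\xi^{(3)}\le u^{(3)}+c_s^{(3)},
$$
with equality on the right for rarefactions. Moreover, $c_s^{(3)}\to0$ as $p\to0$.

Similarly, the states to the right of a given state $U$ across a 1-wave have a strictly decreasing velocity $u^{(1)}(p)$. The smallest speed in this wave is nonincreasing in $p$, and for rarefactions, it equals $u-c_s$, evaluated at $U$. The Riemann solution consists of a 1-wave, a contact discontinuity, and a 3-wave, where the intermediate pressure solves $u^{(1)}(p)=u^{(3)}(p)$. If there is no such pressure, it consists of two rarefactions that end in vacuum.

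\begin{proof}[Proof of Theorem \ref{thm.riem}]
We distinguish three cases, according to the sign of $u^{(3)}$ at the wall pressure $p_W=1$.

{\em Case 1: $u^{(3)}(1)=0$.} We take $F=M_W$ and $U=W$. The Riemann solution consists of a contact discontinuity at rest and a 3-wave of positive speed.

{\em Case 2: $u^{(3)}(1)>0$.} Let $d=\max(25P^2-16qE,0)^{1/2}$ and
$$
  u^\flat=\frac{2E}{5P+d},\qquad p^\flat=\frac{3P+d}{8}.
$$
By \eqref{RH}, if $J=J(U)$ with $u>0$, these are the velocity and the pressure of the state with flux $J$ and $\Ma\le1$. The function $\Delta=u^\flat-u^{(3)}(p^\flat)$ satisfies $\Delta(0,1,0)=-u^{(3)}(1)<0$. Let $U\in\B$ be given by Proposition \ref{prop.evap}.

If $U$ is subsonic, then $u=u^{(3)}(p)$. There is no 1-wave, and the other waves have speeds of at least $u>0$.

If $\Ma(U)\ge1$, the 1-wave from $U$ to the pressure $p^\flat$ is the standing shock that leads to $\widehat U$, or, for sonic $U$, the trivial wave of speed zero. Thus, $u^{(1)}(p^\flat)=u^\flat\le u^{(3)}(p^\flat)$. It follows that the intermediate pressure is at most $p^\flat$, or that a vacuum appears. In both cases, the 1-wave has nonnegative speeds, and so have the waves to its right.

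{\em Case 3: $u^{(3)}(1)<0$.} There exists $p_0>1$ with $u^{(3)}(p_0)=0$. Since $\xi^{(3)}$ is positive at $p_0$ and negative for small $p$, there exists $p_1<p_0$ with $\xi^{(3)}(p_1)=0$. For $p_1\le p<p_0$, the state $U^{(3)}(p)$ satisfies $u<0\le\xi^{(3)}\le u+c_s$. So it has $\Ma\le1$, and it is joined to $U_\infty$ by a wave with nonnegative speeds. If one of these states belongs to $\B$, the proof is finished. Assume that none does.

We claim that for $p_*<p_0$ close to $p_0$, there is no layer with far field $U_*=U^{(3)}(p_*)$ and inflow $tM_W$, $0\le t\le1$. As $p_*\to p_0$, we have $P\to p_0$, while $\Gamma_i$, $E$, and $\Phi(U_*)$ are of order $|u_*|\to0$. The Cauchy--Schwarz inequality for the part $v_1<0$ of $F(0)$ gives
$$
  (P-t/2)^2\le(|q|+Ct)(|E|+Ct),
$$
so that $t\ge c>0$. Then $\Psi_J(tW)-\Phi(F(0))\le\Psi_J(tW)-\Phi(U_*)\le C|u_*|$. Lemma \ref{lem.P} yields $P\le1+C|u_*|^{1/2}$, which contradicts $P\to p_0>1$ and proves the claim.

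We fix such a $p_*>p_1$ with $\Ma(U_*)<1/\sqrt5$ and consider the following path. First, the state is $U_*$ and $t_s$ increases from $0$ to $1$. Then $t_s=1$ and the state is $U^{(3)}(p)$, with $p$ decreasing from $p_*$ to $p_1$. This path satisfies the assumptions of Proposition \ref{prop.cond}.

Its end point $U^{(3)}(p_1)$ is sonic if the 3-wave is a rarefaction. Otherwise, the 3-wave is a standing shock, and the end point is conjugate to $U_\infty$. In both cases, its Mach number exceeds $1/\sqrt5$. Proposition \ref{prop.cond} (ii) gives a layer with inflow $M_W$ and flux $J(U^{(3)}(p_1))$. Since $U^{(3)}(p_1)\notin\B$, the wave must be a shock, and the far field is $U=U_\infty$. The Riemann solution is then constant, which completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABT03} K.~Aoki, C.~Bardos, and S.~Takata. Knudsen layer for gas mixtures. {\em J. Stat. Phys.} 112 (2003), 629--655.

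\bibitem{ASY90} K.~Aoki, Y.~Sone, and T.~Yamada. Numerical analysis of gas flows condensing on its plane condensed phase on the basis of kinetic theory. {\em Phys. Fluids A} 2 (1990), 1867--1878.

\bibitem{ArNo98} L.~Arkeryd and A.~Nouri. The stationary Boltzmann equation in the slab with given weighted mass for hard and soft forces. {\em Ann. Scuola Norm. Sup. Pisa} 27 (1998), 533--556.

\bibitem{ArNo00a} L.~Arkeryd and A.~Nouri. $L^1$ solutions to the stationary Boltzmann equation in a slab. {\em Ann. Fac. Sci. Toulouse Math.} 9 (2000), 375--413.

\bibitem{ArNo00b} L.~Arkeryd and A.~Nouri. On the Milne problem and the hydrodynamic limit for a steady Boltzmann equation model. {\em J. Stat. Phys.} 99 (2000), 993--1019.

\bibitem{ArCe80} M.~Arthur and C.~Cercignani. Non-existence of a steady rarefied supersonic flow in a half-space. {\em Z. Angew. Math. Phys.} 31 (1980), 634--645.

\bibitem{BCN86} C.~Bardos, R.~Caflisch, and B.~Nicolaenko. The Milne and Kramers problems for the Boltzmann equation of a hard sphere gas. {\em Commun. Pure Appl. Math.} 39 (1986), 323--352.

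\bibitem{BGS06} C.~Bardos, F.~Golse, and Y.~Sone. Half-space problems for the Boltzmann equation: a survey. {\em J. Stat. Phys.} 124 (2006), 275--300.

\bibitem{BeGo21} N.~Bernhoff and F.~Golse. On the boundary layer equations with phase transition in the kinetic theory of gases. {\em Arch. Ration. Mech. Anal.} 240 (2021), 51--98.

\bibitem{Bob97} A.~Bobylev. Moment inequalities for the Boltzmann equation and applications to spatially homogeneous problems. {\em J. Stat. Phys.} 88 (1997), 1183--1214.

\bibitem{BGH01} A.~Bobylev, R.~Grzhibovskis, and A.~Heintz. Entropy inequalities for evaporation/condensation problem in rarefied gas dynamics. {\em J. Stat. Phys.} 102 (2001), 1151--1176.

\bibitem{BrDa16} M.~Briant and E.~Daus. The Boltzmann equation for a multi-species mixture close to global equilibrium. {\em Arch. Ration. Mech. Anal.} 222 (2016), 1367--1443.

\bibitem{Car57} T.~Carleman. {\em Probl\`emes math\'ematiques dans la th\'eorie cin\'etique des gaz}. Almqvist \& Wiksells, Uppsala, 1957.

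\bibitem{CIP94} C.~Cercignani, R.~Illner, and M.~Pulvirenti. {\em The Mathematical Theory of Dilute Gases}. Springer, New York, 1994.

\bibitem{CGS88} F.~Coron, F.~Golse, and C.~Sulem. A classification of well-posed kinetic layer problems. {\em Commun. Pure Appl. Math.} 41 (1988), 409--435.

\bibitem{DJMZ16} E.~Daus, A.~J\"ungel, C.~Mouhot, and N.~Zamponi. Hypocoercivity for a linearized multispecies Boltzmann system. {\em SIAM J. Math. Anal.} 48 (2016), 538--568.

\bibitem{DLZ26} R.~Duan, Z.~Li, and Z.~Zhang. Shock profiles for the cutoff Boltzmann equation of a binary gas mixture. Preprint, 2026. arXiv:2608.23056.

\bibitem{DuLe88} F.~Dubois and P.~LeFloch. Boundary conditions for nonlinear hyperbolic systems of conservation laws. {\em J. Differential Equations} 71 (1988), 93--122.

\bibitem{LeSc34} J.~Leray and J.~Schauder. Topologie et \'equations fonctionnelles. {\em Ann. Sci. \'Ecole Norm. Sup.} 51 (1934), 45--78.

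\bibitem{Lio94} P.-L.~Lions. Compactness in Boltzmann's equation via Fourier integral operators and applications I. {\em J. Math. Kyoto Univ.} 34 (1994), 391--427.

\bibitem{LiYu13} T.-P.~Liu and S.-H.~Yu. Invariant manifolds for steady Boltzmann flows and applications. {\em Arch. Ration. Mech. Anal.} 209 (2013), 869--997.

\bibitem{Maw99} J.~Mawhin. Leray--Schauder degree: a half century of extensions and applications. {\em Topol. Methods Nonlinear Anal.} 14 (1999), 195--228.

\bibitem{ObSt82} D.~Oberlin and E.~Stein. Mapping properties of the Radon transform. {\em Indiana Univ. Math. J.} 31 (1982), 641--650.

\bibitem{Smo94} J.~Smoller. {\em Shock Waves and Reaction-Diffusion Equations}. Second edition. Springer, New York, 1994.

\bibitem{Son07} Y.~Sone. {\em Molecular Gas Dynamics: Theory, Techniques, and Applications}. Birkh\"auser, Boston, 2007.

\bibitem{STG01} Y.~Sone, S.~Takata, and F.~Golse. Notes on the boundary conditions for fluid-dynamic equations on the interface of a gas and its condensed phase. {\em Phys. Fluids} 13 (2001), 324--334.

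\bibitem{UYY03} S.~Ukai, T.~Yang, and S.-H.~Yu. Nonlinear boundary layers of the Boltzmann equation: I. Existence. {\em Commun. Math. Phys.} 236 (2003), 373--393.

\bibitem{Vil02} C.~Villani. A review of mathematical topics in collisional kinetic theory. In: {\em Handbook of Mathematical Fluid Dynamics}, Vol.~I, pp.~71--305. North-Holland, Amsterdam, 2002.

\end{thebibliography}

\end{document}
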